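\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfJ}{\mathbf{J}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\DHm}{\mathrm{DH}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\triv}{\mathrm{triv}}
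\newcommand{\red}{\mathrm{red}}
\newcommand{\Xdiv}{X^{\mathrm{div}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Destabilizing filtrations in the cscK problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a polarized manifold admits a constant scalar curvature K\"ahler metric if and only if it is K-polystable for filtrations with rational weights. No uniformity is required, and the automorphism group is arbitrary. The main step is an a priori estimate: the Monge-Amp\`ere measure of a minimizer of the non-Archimedean Mabuchi functional is supported on valuations of bounded log discrepancy. We also show that the supremum in Donaldson's lower bound for the Calabi functional is attained by a filtration, and that the cscK locus of a smooth polarized family is constructible, and Zariski open when the automorphism groups are finite.
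\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $L$ be an ample line bundle on a connected complex projective manifold $X$ of dimension $n$. The Yau-Tian-Donaldson (YTD) problem is to decide algebraically whether $c_1(L)$ contains a constant scalar curvature K\"ahler (cscK) metric. Building on \cite{BBJ21, CC21}, C. Li \cite{Li22} showed that uniform K-stability for models is sufficient. His hypothesis has since been weakened in two directions. Trusiani \cite{Tru26} proved that a \emph{uniform} inequality for the non-Archimedean Mabuchi functional $\bfM$ on the space $\cH$ of test configurations is enough. Boucksom-Jonsson \cite{BJ25b} proved that uniformity can be dropped if $\bfM$ is tested on the whole space $\cE^1$ of finite energy non-Archimedean metrics; see also \cite{DZ25}. The two improvements cannot be made together, because J. Liu \cite{Liu26} has found a K-polystable fivefold without a cscK metric.

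It remains to understand how regular a destabilizing object can be. An element of $\cE^1$ may be unbounded or discontinuous, and need not come from a filtration of the section ring. We show that none of this happens for minimizers of $\bfM$. Write $A$ for the log discrepancy function on the Berkovich space $X^\NA$. The other notation is recalled in section \ref{sec-pre}.

\begin{defn}
A metric $\phi\in\cE^1$ has bounded discrepancy if $\MA(\phi)$ is supported in $\{A\le k\}$ for some $k<\infty$.
\end{defn}

\begin{thm}\label{thm-reg}
There is a constant $C=C(X,L)$ with the following property. Assume that $\bfM\ge0$ on $\cE^1$, and that $\phi\in\cE^1$ satisfies $\bfM(\phi)=0$. Then $\MA(\phi)$ is supported in $\{A\le C\,\bfJ(\phi)\}$, and $\phi$ is continuous.
\end{thm}

Sz\'ekelyhidi \cite{Sze15, Sze14} proposed that filtrations should replace test configurations in the YTD conjecture. He defined the Futaki invariant $\Fut(\cF)$ of a filtration as the lower limit of the Donaldson-Futaki invariants of its finitely generated approximations. We use this definition for \emph{rational} filtrations, meaning those with rational jumping numbers (see section \ref{sec-filt}).

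\begin{defn}
$(X,L)$ is K-polystable for filtrations if $\Fut(\cF)\ge0$ for every rational filtration $\cF$, and equality holds only when the associated metric $\phi_\cF$ is a real product.
\end{defn}

If $\Aut(X,L)/\bC^*$ is finite, this says that $\Fut(\cF)>0$ whenever $\|\cF\|_2>0$. Our main result is:

\begin{thm}\label{thm-main}
$(X,L)$ admits a cscK metric if and only if it is K-polystable for filtrations. More precisely, if there is no cscK metric, then there is a rational filtration $\cF$ such that $\phi_\cF$ is continuous, has bounded discrepancy, is not a real product, and
\[
\Fut(\cF)=\bfM(\phi_\cF)\le 0.
\]
\end{thm}

The necessity of the condition follows from known results. For toric manifolds, the sufficiency of stability with respect to toric filtrations is due to Li-Lian-Sheng \cite{LLS21}. By \cite{Liu26}, one cannot replace filtrations by test configurations in Theorem \ref{thm-main}.

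\begin{rem}
The filtrations in \cite{Sze15} have integer jumping numbers. The difference matters, since the Donaldson-Futaki invariant is not homogeneous under normalized base change. Our construction does not bound the denominators, and we do not prove the theorem for integer filtrations. Nor do we know whether $\MA(\phi_\cF)$ can be taken to have finite support.
\end{rem}

To pass from metrics to filtrations, we need to approximate the Mabuchi functional in the uniform topology.

\begin{thm}\label{thm-approx}
If $\phi\in\cE^1$ has bounded discrepancy, then there are $\psi_j\in\cH$ and $C>0$ with $\sup|\psi_j-\phi|\le C/j$ and $\bfM(\psi_j)\le \bfM(\phi)+C/j$. In particular $\phi$ is continuous and $\bfM(\psi_j)\to\bfM(\phi)$.
\end{thm}

Approximation in the strong topology was conjectured by Boucksom-Jonsson and proved by Trusiani \cite{Tru26}. Our argument is different. It starts from the psh envelope of $u+tA$, which goes back to Xia and was shown by Darvas-Zhang \cite{DZ25, DZ26} to be continuous and to regularize the entropy. We observe that, after multiplying $u$ by a factor close to $1$, the envelope is governed by an adjoint ring, and so is a test configuration by \cite{BCHM10}. The use of the minimal model program to lower the Futaki invariant originates in \cite{LX14}.

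The same methods have two further applications. The first concerns the number
\[
\kappa=\sup\{-\bfM(u)/\|u\|_2\ ;\ u\in\cH \text{ nonconstant}\},
\]
which is, up to normalization, Donaldson's lower bound for the Calabi functional \cite{Don05}. For the sharpness of this bound see \cite{Xia21, His26, LW26}. Xia \cite{Xia21} constructed an optimal geodesic ray, and Sz\'ekelyhidi \cite{Sze08} an optimal convex function in the toric case. Whether the supremum is attained is left aside in \cite{His26}.

\begin{thm}\label{thm-opt}
If $\kappa>0$, then there is a rational filtration $\cF$, with $\phi_\cF$ continuous and of bounded discrepancy, such that $-\Fut(\cF)=\kappa\|\cF\|_2>0$.
\end{thm}

The second application answers the question of Zariski openness raised by Donaldson \cite{Don15}.

\begin{thm}\label{thm-open}
Let $(\cX,\cL)\to S$ be a smooth projective family of polarized manifolds over a complex algebraic variety, and let $U$ be the set of $s\in S(\bC)$ such that $(X_s,L_s)$ admits a cscK metric. Then $U$ is constructible. The set of $s\in U$ for which $\Aut(X_s,L_s)/\bC^*$ is finite is Zariski open.
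\end{thm}

For finite automorphism groups, Dervan \cite{Der25} proved that the cscK condition holds at a very general point once it holds at one point. In the Fano case Zariski openness is known \cite{Don15, BL22}. As in \cite{BL22}, our proof rests on an approximation of a stability threshold that is uniform in the family.

Section \ref{sec-pre} collects the results that we quote. In section \ref{sec-trunc} we introduce a truncation that lowers $\bfM$, and prove Theorem \ref{thm-reg}. Theorem \ref{thm-approx} is proved in section \ref{sec-adj}, and the remaining theorems in section \ref{sec-exist}.

\section{Preliminaries}\label{sec-pre}

\subsection{Non-Archimedean metrics}

We follow \cite{BJ22, Li22}, with three simplifications. Metrics on $L^\NA$ are identified with functions on $X^\NA$ by subtracting the trivial metric. The superscript $\NA$ is dropped from spaces of metrics and from functionals. Measures and functionals are divided by $V=L^n$, so that $\MA(\phi)$ is a probability measure. We write $R_m=H^0(X,mL)$, and $\Xdiv$ for the set of divisorial valuations, including the trivial one $v_\triv$. For a section $e$ we put $\log|e|(v)=-v(e)$. The space $\cH$ consists of the functions $r^{-1}\max_i(\log|e_i|+\lambda_i)$, where the $e_i\in R_r$ have no common zero and $\lambda_i\in\bQ$.

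We use the following standard facts from \cite{BFJ15, BFJ16, BJ22, BJ25a}; see also \cite[section 2]{Li22}.

\begin{enumerate}
\item[(P1)] Any $\phi\in\PSH$ is upper semicontinuous and finite on $\Xdiv$, and $\sup\phi=\phi(v_\triv)$. For a valuation $v$, the function $s\mapsto\phi(sv)$ is convex and nonincreasing on $[0,\infty)$. The function $A$ is lower semicontinuous, satisfies $A(sv)=sA(v)$, and is positive away from $v_\triv$.

\item[(P2)] Let $\cY$ be a dominating SNC model, with dual complex $\Delta_\cY$ and retraction $r_\cY$. Divisorial points are dense in $\Delta_\cY$. On each face, $A$ is affine and $\phi\in\PSH$ is continuous and convex. As $\cY$ grows, $\phi\circ r_\cY$ decreases to $\phi$ and $A\circ r_\cY$ increases to $A$.

\item[(P3)] The energy $\bfE$ and the operator $\MA$ are continuous along decreasing nets in $\cE^1$. For $\phi,\psi\in\cE^1$,
\begin{equation}\label{eq-conc}
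\int(\psi-\phi)\,\MA(\psi)\le \bfE(\psi)-\bfE(\phi)\le\int(\psi-\phi)\,\MA(\phi).
\end{equation}
If $\phi\le\psi$ and $\bfE(\phi)=\bfE(\psi)$, then $\phi=\psi$.

\item[(P4)] Let $\phi,\psi\in\cE^1$. Then $\MA(\max(\phi,\psi))=\MA(\phi)$ on $\{\phi>\psi\}$ (locality). If $\psi\le\phi$ holds $\MA(\phi)$-almost everywhere, then it holds everywhere (domination).

\item[(P5)] For a nonempty finite set $\Sigma\subset\Xdiv$ and $h:\Sigma\to\bR$, the envelope
\[
P_\Sigma(h)=\sup\{\psi\in\PSH\ ;\ \psi\le h\text{ on }\Sigma\}
\]
is continuous and psh. Its Monge-Amp\`ere measure is supported on the set of $v\in\Sigma$ where $P_\Sigma(h)(v)=h(v)$.
\end{enumerate}

We also need approximation by multiplier ideals \cite[sections 5--6]{BBJ21}. Choose $m_0$ such that $m_0L-K_X-(n+1)H$ is ample for some very ample $H$.

\begin{enumerate}
\item[(P6)] Let $\phi\in\cE^1$ with $\sup\phi=0$, let $m\ge1$, and put $r=m+m_0$. There are a basis $(e_i)$ of $R_r$ and integers $\lambda_i\ge0$ such that $u_m=r^{-1}\max_i(\log|e_i|-\lambda_i)$ lies in $\cH$ and
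\begin{equation}\label{eq-dem}
m\phi\le r\,u_m\le m\phi+A+1.
\end{equation}
If $\phi$ is invariant under a torus in $\Aut(X,L)$, the $e_i$ can be taken to be eigenvectors.
\end{enumerate}

Here $u_m$ is defined by the multiplier ideal of $m$ times the maximal geodesic ray of $\phi$. The inequalities \eqref{eq-dem} are usually stated on $\Xdiv$, and they extend to $X^\NA$ by (P2). Note that $\phi\le u_m\le0$.

For $v\in\Xdiv$ let $T(v)=\sup\{v(e)/m\ ;\ m\ge1,\ 0\ne e\in R_m\}$. If $\alpha>0$ denotes Tian's invariant of $(X,L)$, then $T\le A/\alpha$ (see \cite{BlJ20}).

\subsection{Energy functionals}

We have $\bfJ(\phi)=\sup\phi-\bfE(\phi)$ and $\bfH(\phi)=\int A\,\MA(\phi)$. For a line bundle $Q$ on $X$, let $\bfE^Q$ be the twisted energy of \cite{Li22}. On a test configuration it is the intersection number $V^{-1}Q\cdot\bar\cL^n$. It is linear in $Q$, vanishes at $\phi=0$, and is nondecreasing in $\phi$ when $Q$ is ample. The Mabuchi functional is
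\[
\bfM=\bfH+\bfE^{K_X}+\underline{S}\,\bfE,\qquad \underline{S}=-nV^{-1}K_X\cdot L^{n-1}.
\]
It is translation invariant and lower semicontinuous in the strong topology.

Fix an integer $a\ge1$ such that $Q:=aL-K_X$ is ample, and put
\[
b=(n+1)a+\underline{S}=a+nV^{-1}Q\cdot L^{n-1}>0.
\]
The definitions give $\bfE^L(\phi)=(n+1)\bfE(\phi)-\int\phi\,\MA(\phi)$. Since $\bfE^{K_X}=a\bfE^L-\bfE^Q$, we obtain the form of $\bfM$ used throughout:
\begin{equation}\label{eq-M}
\bfM(\phi)=\int(A-a\phi)\,\MA(\phi)+b\,\bfE(\phi)-\bfE^Q(\phi).
\end{equation}

\subsection{Filtrations}\label{sec-filt}

Filtrations of $R=\bigoplus R_m$ are indexed by $\bR$, and are decreasing, left continuous, multiplicative and linearly bounded. A filtration $\cF$ is \emph{rational} if its jumping numbers on each $R_m$ are rational.

For $r\gg1$, the filtration of $R_r$ generates a filtration $\cF^{(r)}$ of $\bigoplus_p R_{rp}$ and defines a metric $\FS_r(\cF)\in\cH$. Let $w_r(m)$ be the sum of the jumping numbers of $\cF^{(r)}$ on $R_m$. Define
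\[
\frac{w_r(m)}{m\dim R_m}=F_0-\frac{\DF(\cF^{(r)})}{2m}+O(m^{-2}),\qquad
\Fut(\cF)=\liminf_{r\to\infty}\DF(\cF^{(r)}).
\]
Multiplying the jumping numbers of $\cF^{(r)}$ by a common denominator $d$ gives an ample test configuration, possibly not normal, with Donaldson-Futaki invariant $d\cdot\DF(\cF^{(r)})$. By \cite{BHJ17} and the homogeneity of $\bfM$, we have $\DF(\cF^{(r)})\ge\bfM(\FS_r(\cF))$.

Let $\phi_\cF$ be the upper semicontinuous regularization of $\sup_r\FS_r(\cF)$. It is a bounded psh metric. The sequence $r\,\FS_r(\cF)$ is superadditive, so $\FS_r(\cF)\to\phi_\cF$ strongly (see \cite{BJ25a}). Hence
\begin{equation}\label{eq-FutM}
\Fut(\cF)\ge\bfM(\phi_\cF).
\end{equation}

Conversely, $u\in\cH$ defines the filtration
\begin{equation}\label{eq-Fu}
\cF_u^\lambda R_m=\{e\in R_m\ ;\ v(e)+mu(v)\ge\lambda\text{ for all }v\in\Xdiv\}.
\end{equation}
It suffices to test the finitely many Rees valuations of $u$, so $\cF_u$ is rational. The Duistermaat-Heckman measure $\DHm(u)$ is the limit distribution of its normalized jumping numbers. The barycenter of $\DHm(u)$ is $\bfE(u)$, the maximum of its support is $\sup u$, and its standard deviation is denoted by $\|u\|_2$. The map $\DHm$ commutes with translations and is monotone for the stochastic order. It therefore extends continuously, with these properties, to uniform limits of elements of $\cH$. If $\phi_\cF$ is continuous, then the $L^2$-norm $\|\cF\|_2$ equals $\|\phi_\cF\|_2$.

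\subsection{Known criteria for cscK metrics}

Let $\bT\subset\Aut(X,L)$ be a torus, with real cocharacter space $N_\bR$. A $\bT$-invariant $\phi\in\cE^1$ has twists $\phi_\xi$ for $\xi\in N_\bR$. If the $e_i$ are eigenvectors of weights $\chi_i$, then twisting $r^{-1}\max_i(\log|e_i|+\lambda_i)$ replaces $\lambda_i$ by $\lambda_i+\langle\chi_i,\xi\rangle$. A \emph{real product} is a twist of a constant function, for some torus. Twisting preserves the order. Moreover $\bfE(\phi_\xi)-\bfE(\phi)$ depends only on $\xi$ and on the weights of $\bT$ on $R$ \cite[section 2.1.3]{Li22}. Thus $\bfJ_\bT(\phi):=\inf_\xi\bfJ(\phi_\xi)$ satisfies
\begin{equation}\label{eq-JT}
\bfJ_\bT(\psi)\ge\bfJ_\bT(\phi)-\big(\bfE(\psi)-\bfE(\phi)\big)\quad\text{whenever }\psi\ge\phi.
\end{equation}

\begin{thm}[{\cite[Theorem A]{BJ25b}}]\label{thm-BJ}
$(X,L)$ admits a cscK metric if and only if $\bfM\ge0$ on $\cE^1$, with equality only on real products.
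\end{thm}

\begin{thm}[\cite{His16b, Li22}]\label{thm-Li}
Let $\bT$ be a maximal torus of $\Aut(X,L)$.
\begin{enumerate}
\item If there is a cscK metric, then there is $\gamma>0$ such that $\bfM\ge\gamma\,\bfJ_\bT$ on the $\bT$-invariant elements of $\cH$.
\item If the Futaki character vanishes on $\bT$ and there is no cscK metric, then there is a $\bT$-invariant $\phi\in\cE^1$ with $\sup\phi=0$, $\bfJ(\phi)=\bfJ_\bT(\phi)=1$ and $\bfM(\phi)\le0$.
\end{enumerate}
\end{thm}

The second statement is contained in Corollary 6.1 and the proof of Proposition 6.2 of \cite{Li22}.

\section{Metrics of bounded discrepancy}\label{sec-trunc}

We first show that a metric of finite energy grows sublinearly in $A$.

\begin{lem}\label{lem-growth}
Let $\phi\in\cE^1$ with $\sup\phi=0$. On $\{A<\infty\}$ we have
\begin{equation}\label{eq-growth}
|\phi|\le A/\alpha,\qquad |\phi|^{n+1}\le(n+1)\alpha^{-n}\,\bfJ(\phi)\,A^n.
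\end{equation}
Consequently, with $c_0=1+m_0/\alpha$, the metrics of (P6) satisfy
\begin{equation}\label{eq-um}
0\le u_m-\phi\le c_0(A+1)/m\quad\text{on }\{A<\infty\}.
\end{equation}
\end{lem}

\begin{proof}
By (P2), it is enough to prove \eqref{eq-growth} at a nontrivial point $v=c\cdot\mathrm{ord}_F$ of $\Xdiv$. We have $u_m(v)\to\phi(v)$, $\sup u_m=0$ and $\bfJ(u_m)\le\bfJ(\phi)$, so we may assume that $\phi\in\cH$.

Put $d=-\phi(v)$ and $T=T(v)$. Since $\sup\phi=0$, we have $\phi\ge r^{-1}\log|e|$ for some nonzero $e\in R_r$. Hence $d\le T\le A(v)/\alpha$, which is the first inequality.

Let $\Delta$ be the Okounkov body of $L$ for a flag beginning with $F$ on a smooth model of $X$ \cite{LM09}. The function $cx_1$ maps $\Delta$ onto $[0,T]$. For $0\le x\le T$, the homothety of ratio $x/T$ centered at a point of $\Delta\cap\{x_1=0\}$ sends $\Delta$ into $\Delta\cap\{cx_1\le x\}$. So the sections $e\in R_m$ with $v(e)\ge mx$ form a subspace whose dimension is asymptotically at most $(1-(x/T)^n)\dim R_m$. By \eqref{eq-Fu}, this subspace contains $\cF_\phi^{m(x-d)}R_m$. Therefore $\DHm(\phi)\big((-\infty,x-d]\big)\ge(x/T)^n$, and
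\[
\bfJ(\phi)=\int_{-\infty}^0\DHm(\phi)\big((-\infty,\lambda]\big)\,d\lambda\ge\int_0^d(x/T)^n\,dx=\frac{d^{n+1}}{(n+1)T^n}.
\]
This gives the second inequality. Finally, \eqref{eq-dem} gives $(m+m_0)(u_m-\phi)\le m_0|\phi|+A+1$, and \eqref{eq-um} follows.
\end{proof}

The next proposition is the key estimate. We keep $\phi$ on a sublevel set of $A-a\phi$ and take the largest psh extension. The function $A-a\phi$ plays the role of the combination of the logarithmic volume ratio and the K\"ahler potential in the estimates of Chen-Cheng \cite{CC21}.

\begin{prop}\label{prop-trunc}
For every $\Lambda>0$ there is $C=C(X,L,\Lambda)$ with the following property. If $\phi\in\cE^1$ and $\bfH(\phi)<\infty$, then there is $\phi'\in\cE^1$ with $\phi\le\phi'\le\sup\phi$ such that $\MA(\phi')$ is supported in $\{A\le C\,\bfJ(\phi)\}$ and
\begin{equation}\label{eq-trunc}
\bfM(\phi')+\Lambda\big(\bfE(\phi')-\bfE(\phi)\big)\le\bfM(\phi).
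\end{equation}
\end{prop}

\begin{proof}
We may assume that $\sup\phi=0$. If $\bfJ(\phi)=0$, then $\phi=0$ and we take $\phi'=0$. Otherwise set
\[
\eta=\frac1{b+\Lambda},\qquad C=\frac{(n+1)(1+a/\alpha)}{\alpha^n\eta^{n+1}},\qquad k=C\,\bfJ(\phi)>0,
\]
and
\[
\mu=\MA(\phi),\qquad G=A-a\phi,\qquad K=\{G\le k\}.
\]
The function $G$ is nonnegative, lower semicontinuous and $\mu$-integrable. So $K$ is compact, and $v_\triv\in K\subset\{A\le k\}$. If $0<A(v)<\infty$, then $s\mapsto G(sv)$ is continuous and strictly increasing on $(0,\infty)$ by (P1), and it tends to $0$ as $s\to0$ by \eqref{eq-growth}.

\medskip\noindent
{\bf Step 1: Construction of $\phi'$.}
Let $\Sigma$ run over the finite subsets of $K\cap\Xdiv$ that contain $v_\triv$. The envelopes $P_\Sigma(\phi|_\Sigma)$ form a decreasing net between $\phi$ and $0$. Let $\phi'\in\cE^1$ be its limit and put $\mu'=\MA(\phi')$. By (P3) and (P5), $\mu'$ is supported in $K$.

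By construction $\phi'=\phi$ on $K\cap\Xdiv$. We claim that this holds on all of $K$. Let $v\in K$ and $0<s<1$. By (P2), $G(r_\cY(sv))\le G(sv)<k$ for every $\cY$. As $G$ is continuous on $\Delta_\cY$, the point $r_\cY(sv)$ is a limit of points of $\Delta_\cY\cap K\cap\Xdiv$. So $\phi'$ and $\phi$ agree at $r_\cY(sv)$. Letting $\cY$ grow and then $s\to1$ proves the claim.

\medskip\noindent
{\bf Step 2: The gain in the first term of \eqref{eq-M}.}
For $\epsilon>0$ we have $K\subset\{\phi+\epsilon>\phi'\}$, so locality gives $\MA(\max(\phi+\epsilon,\phi'))\ge\mathbf{1}_K\mu$. Letting $\epsilon\to0$, we get $\mu'\ge\mathbf{1}_K\mu$. Thus $\mu'-\mathbf{1}_K\mu$ is a positive measure of mass $1-\mu(K)$ carried by $K$. Since $A-a\phi'=G\le k$ on $K$,
\begin{equation}\label{eq-gain}
\int(A-a\phi')\,d\mu'\le\int_KG\,d\mu+k(1-\mu(K))=\int G\,d\mu-\int(G-k)_+\,d\mu.
\end{equation}

\medskip\noindent
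{\bf Step 3: The loss in the energy.}
We claim that
\begin{equation}\label{eq-point}
\phi'-\phi\le\eta\,(G-k)_+\quad\text{on }\{A<\infty\}.
\end{equation}
On $K$ both sides vanish. If $G(v)>k$, choose $s\in(0,1)$ such that $w=sv$ satisfies $G(w)=k$. By monotonicity, $\phi'(v)\le\phi'(w)=\phi(w)$. By convexity, $\phi(w)\le s\phi(v)$. Hence
\[
\phi'(v)-\phi(v)\le\phi(w)-\phi(v)\le(s^{-1}-1)\,|\phi(w)|.
\]
On the other hand,
\[
G(v)-k\ge A(v)-A(w)=(s^{-1}-1)\,A(w).
\]
So it suffices to show that $|\phi(w)|\le\eta A(w)$. The first inequality in \eqref{eq-growth} gives $k=G(w)\le(1+a/\alpha)A(w)$. The second then gives
\[
\left(\frac{|\phi(w)|}{A(w)}\right)^{n+1}\le\frac{(n+1)\,\bfJ(\phi)}{\alpha^nA(w)}\le\frac{(n+1)(1+a/\alpha)\,\bfJ(\phi)}{\alpha^nk}=\eta^{n+1}.
\]
This proves \eqref{eq-point}. Since $A<\infty$ holds $\mu$-almost everywhere, \eqref{eq-conc} yields
\begin{equation}\label{eq-loss}
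(b+\Lambda)\big(\bfE(\phi')-\bfE(\phi)\big)\le\int(G-k)_+\,d\mu.
\end{equation}

Finally $\bfE^Q(\phi')\ge\bfE^Q(\phi)$. Inserting this, \eqref{eq-gain} and \eqref{eq-loss} into \eqref{eq-M} gives \eqref{eq-trunc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-reg}]
Since $\bfM(\phi)=0$, the entropy of $\phi$ is finite. Apply Proposition \ref{prop-trunc} with $\Lambda=1$. As $\bfM(\phi')\ge0$, we get $\bfE(\phi')=\bfE(\phi)$, so $\phi'=\phi$ by (P3). Thus $\MA(\phi)$ is supported in $\{A\le k\}$ with $k=C\,\bfJ(\phi)$.

Normalize by $\sup\phi=0$. By \eqref{eq-um}, the inequality $u_m-c_0(k+1)/m\le\phi$ holds on the support of $\MA(\phi)$. By domination it holds everywhere. So $u_m\to\phi$ uniformly, and $\phi$ is continuous.
\end{proof}

\section{Approximation by adjoint test configurations}\label{sec-adj}

Let $u\in\cH$ with $u\le0$, and let $t\in\bQ$ with $0<t<1/a$. Consider the function
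\[
h=(1-at)u+tA=u+t(A-au).
\]
Represent $u$ by a semiample test configuration $(\cY,\cL_u=\rho^*L+D_u)$, where $\rho:\cY\to X\times\bC$ is a dominating SNC model. Write $\cY_0=\sum b_iE_i$, and let $\Sigma=\{v_i\}$ be the set of vertices of $\Delta_\cY$. It contains $v_\triv$. Put
\begin{equation}\label{eq-N}
\cN=\rho^*L+(1-at)D_u+t\big(K_{\cY/X\times\bC}+\cY_{0,\red}-\cY_0\big)=\rho^*L+\sum_ib_ih(v_i)E_i.
\end{equation}

\begin{lem}\label{lem-adj}
There is a largest psh function $\psi=\psi_t(u)$ with $\psi\le h$. It belongs to $\cH$ and satisfies $u\le\psi\le0$. Moreover $\psi=h$ on the support of $\MA(\psi)$.
\end{lem}

\begin{proof}
The model function of $\cN$ is $f=(1-at)u+t\,A\circ r_\cY\le h$. By (P2), a psh function is at most $f$ if and only if it is at most $f=h$ on $\Sigma$. So $\psi=P_\Sigma(h|_\Sigma)$ is at once the largest psh function below $f$ and the largest one below $h$. The assertion on $\MA(\psi)$ is (P5). The bounds follow from $u\le h$ and $h(v_\triv)\le0$.

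It remains to show that $\psi\in\cH$. Over $\bC$ the divisor $\cY_0$ is principal. So for a small rational $\epsilon>0$,
\[
t^{-1}\cN\sim_\bQ K_\cY+(\cY_{0,\red}-\epsilon\cY_0)+\big[(t^{-1}-a)\cL_u+\rho^*Q\big].
\]
The class in brackets is semiample, and big over $\bC$. If $B$ is a general effective $\bQ$-divisor in this class, then $(\cY,\cY_{0,\red}-\epsilon\cY_0+B)$ is klt with big boundary. By \cite[Theorem 1.2]{BCHM10}, the relative section ring of $\cN$ over $\bC$ is finitely generated. Hence the relative base ideals $\mathfrak b_p$ of $p\cN$ satisfy $\mathfrak b_{pq}=\mathfrak b_p^q$ for all $q$, once $p$ is sufficiently divisible.

The normalized blowup of $\mathfrak b_p$, with exceptional divisor $F_p$, carries the semiample test configuration $\cN-p^{-1}F_p$. The psh envelope of $f$ is the limit of the corresponding elements of $\cH$ (\cite[Theorem 8.5]{BFJ16}, \cite[section 2.1.1]{Li22}). This sequence is stationary for divisible $p$, so $\psi\in\cH$.
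\end{proof}

We estimate $\bfM(\psi)$ through a quantity that involves no entropy:
\begin{equation}\label{eq-Theta}
\Theta_t(u)=\frac{\bfE(\psi)-\bfE(u)}{t}+b\,\bfE(\psi)-\bfE^Q(u),\qquad\psi=\psi_t(u).
\end{equation}
It is a variant of the $K^\beta$ functional of \cite{DZ25}.

\begin{prop}\label{prop-adj}
We have $\bfM(\psi)\le\Theta_t(u)$. Suppose moreover that $\phi\in\cE^1$ has finite entropy and $\phi\le u$. Put
\[
\delta=\int(u-\phi)\,\MA(\phi),\qquad g=\int(A-a\phi)\,\MA(\phi).
\]
Then
\begin{equation}\label{eq-adj}
\bfE(\psi)-\bfE(\phi)\le\delta+tg,\qquad\Theta_t(u)\le\bfM(\phi)+(t^{-1}+b)\,\delta+btg.
\end{equation}
\end{prop}

\begin{proof}
Using $\psi\ge u$, then Lemma \ref{lem-adj}, then \eqref{eq-conc}, we get
\[
\int(A-a\psi)\,\MA(\psi)\le\int(A-au)\,\MA(\psi)=\frac1t\int(\psi-u)\,\MA(\psi)\le\frac{\bfE(\psi)-\bfE(u)}{t}.
\]
Together with $\bfE^Q(\psi)\ge\bfE^Q(u)$ and \eqref{eq-M}, this proves the first assertion.

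Since $\psi\le h$ and $u\ge\phi$, on $\{A<\infty\}$ we have
\begin{equation}\label{eq-psiphi}
0\le\psi-\phi\le(u-\phi)+t(A-a\phi).
\end{equation}
Integrating against $\MA(\phi)$ and using \eqref{eq-conc} gives the first inequality in \eqref{eq-adj}. As $\bfE(u)\ge\bfE(\phi)$ and $\bfE^Q(u)\ge\bfE^Q(\phi)$, we deduce
\[
\Theta_t(u)\le(t^{-1}+b)(\delta+tg)+b\,\bfE(\phi)-\bfE^Q(\phi).
\]
By \eqref{eq-M}, this is the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-approx}]
Translating $\phi$, and later translating $\psi_j$ by rational numbers, we may assume that $\sup\phi=0$. For $j>a$ take $m=j^2$, $t=1/j$ and $\psi_j=\psi_t(u_m)$. On the support of $\MA(\phi)$, the function $A$ is bounded. So is $|\phi|$, by \eqref{eq-growth}, and $u_m-\phi\le C/j^2$ there by \eqref{eq-um}. Thus \eqref{eq-psiphi} gives $\psi_j\le\phi+C/j$ on this support, and hence everywhere by domination. We also have $\psi_j\ge u_m\ge\phi$.

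Since $\delta\le C/j^2$, Proposition \ref{prop-adj} gives $\bfM(\psi_j)\le\bfM(\phi)+C/j$. The convergence of $\bfM(\psi_j)$ follows by lower semicontinuity.
\end{proof}

\section{Existence results for cscK metrics}\label{sec-exist}

\subsection{Stability for filtrations}

\begin{prop}\label{prop-filt}
If $\phi\in\cE^1$ has bounded discrepancy, then there is a rational filtration $\cF$ with $\phi_\cF=\phi$ and $\Fut(\cF)=\bfM(\phi)$.
\end{prop}

\begin{proof}
Take the sequence of Theorem \ref{thm-approx}. After passing to a subsequence and adding rational constants, we may assume that
\[
\phi-3\cdot4^{-j}\le\psi_j\le\phi-4^{-j}.
\]
Then $\psi_j$ increases to $\phi$, and $\bfM(\psi_j)\to\bfM(\phi)$. So the filtrations $\cF_j:=\cF_{\psi_j}$ of \eqref{eq-Fu} are increasing in $j$ and uniformly linearly bounded.

For fixed $j$, a normalized base change of some order $d$ turns $\psi_j$ into a normal ample test configuration with reduced central fiber. In sufficiently divisible degrees, its filtration is $\cF_j$ with the jumping numbers multiplied by $d$. Its Donaldson-Futaki invariant is $d\,\bfM(\psi_j)$ (see \cite[sections 5 and 7]{BHJ17}). So we can choose integers $r_1<r_2<\cdots$ such that
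\[
\FS_{r_j}(\cF_j)=\psi_j,\qquad\DF(\cF_j^{(r_j)})=\bfM(\psi_j).
\]

Define $\cF R_m=\cF_jR_m$ for $r_j\le m<r_{j+1}$, and $\cF R_m=\cF_1R_m$ for $m<r_1$. The index $j$ is nondecreasing in $m$, and the $\cF_j$ increase, so $\cF$ is multiplicative. It is rational and linearly bounded. By \eqref{eq-Fu} we have $\FS_r(\cF)\le\phi$ for all large $r$, while $\FS_{r_j}(\cF)=\psi_j$. Hence $\phi_\cF=\phi$. Finally $\cF^{(r_j)}=\cF_j^{(r_j)}$, so
\[
\Fut(\cF)\le\lim_j\bfM(\psi_j)=\bfM(\phi).
\]
The reverse inequality is \eqref{eq-FutM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
If there is a cscK metric, then $(X,L)$ is K-polystable for filtrations by \eqref{eq-FutM} and Theorem \ref{thm-BJ}.

Suppose that there is none. Assume first that $\bfM$ takes a negative value on $\cE^1$. By Proposition \ref{prop-trunc}, it does so at some $\phi$ of bounded discrepancy. We may arrange that $\phi$ is not a real product. Indeed, suppose that it is one. Then $\phi$ is continuous and nonconstant, since $\bfM(\phi)<0$. By Theorem \ref{thm-approx} we can replace it by some $\psi\in\cH$ with $\bfM(\psi)<0$. If $\psi$ is again a product, use Lemma \ref{lem-nonprod} below.

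If instead $\bfM\ge0$ on $\cE^1$, then Theorem \ref{thm-BJ} provides $\phi\in\cE^1$ with $\bfM(\phi)=0$ that is not a real product. By Theorem \ref{thm-reg}, it has bounded discrepancy.

In both cases $\phi$ is continuous by Theorem \ref{thm-approx}, and Proposition \ref{prop-filt} gives the required filtration.
\end{proof}

\begin{lem}\label{lem-nonprod}
If $\psi\in\cH$ is a product with $\bfM(\psi)<0$, then there is $\psi'\in\cH$ with $\bfM(\psi')<0$ that is not a real product.
\end{lem}

\begin{proof}
The Monge-Amp\`ere measure of a real product is a Dirac mass, being a translate of $\delta_{v_\triv}$ under the twisting action. In particular $\MA(\psi)=\delta_v$ for some $v\in\Xdiv$. Choose $v'\in\Xdiv$ different from $v$. By the non-Archimedean Calabi-Yau theorem \cite{BFJ15, BJ22}, there are $\phi_\epsilon\in\cE^1$ with
\[
\MA(\phi_\epsilon)=(1-\epsilon)\delta_v+\epsilon\delta_{v'},
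\]
and they can be normalized to converge strongly to $\psi$ as $\epsilon\to0$. Their entropies converge as well, so $\bfM(\phi_\epsilon)<0$ for a small $\epsilon>0$. Apply Theorem \ref{thm-approx} to this $\phi_\epsilon$. For large $j$ we have $\bfM(\psi_j)<0$. Also $\MA(\psi_j)$ is not a Dirac mass for large $j$, because the Dirac masses form a weakly closed set.
\end{proof}

\subsection{The optimal destabilizing filtration}

\begin{proof}[Proof of Theorem \ref{thm-opt}]
For a continuous psh metric $u$, put $q(u)=\int\lambda^2\,d\DHm(u)$. Then $q(u)\ge\|u\|_2^2$, with equality when $\bfE(u)=0$. The geodesic ray of $u\in\cH$ has speed $q(u)^{1/2}$ for the normalized $L^2$ Mabuchi metric $d_2$ \cite{His16a}. Its Mabuchi slope is $\bfM(u)$ \cite[Theorem 1.7]{Li22}.

Since $\kappa>0$, some ray has negative Mabuchi slope. In this situation Xia \cite{Xia21} proved that the Mabuchi slope attains a finite minimum among the unit speed geodesic rays in the $d_2$-completion of the space of K\"ahler potentials. Let $\Phi$ be a minimizer. Comparison with the rays of test configurations shows that its slope is at most $-\kappa$. By \cite[Theorems 1.2 and 1.7]{Li22}, $\Phi$ is maximal, and $\phi=\Phi_\NA\in\cE^1$ satisfies $\bfM(\phi)\le-\kappa$.

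Choose $w_j\in\cH$ decreasing to $\phi$. Their rays decrease to $\Phi$ \cite{BBJ21}. At time $1$ they therefore converge in $d_2$ \cite{Dar15}, so that $q(w_j)\to1$. Fix $\Gamma>0$ with $w_1\le\Gamma$. Let $\phi'$ be given by Proposition \ref{prop-trunc} with $\Lambda=\kappa\Gamma$, and put $\epsilon=\bfE(\phi')-\bfE(\phi)\ge0$. Then
\begin{equation}\label{eq-optM}
\bfM(\phi')\le-\kappa(1+\Gamma\epsilon).
\end{equation}

The metric $\phi'$ is continuous by Theorem \ref{thm-approx}. So $w_j'=\max(w_j,\phi')$ converges to $\phi'$ uniformly, by Dini's theorem. We have $w_j\le w_j'\le\Gamma$, and the function $\lambda^2-2\Gamma\lambda$ is decreasing on $(-\infty,\Gamma]$. The monotonicity of $\DHm$ gives
\[
q(w_j')-q(w_j)\le2\Gamma\big(\bfE(w_j')-\bfE(w_j)\big).
\]
In the limit, $\|\phi'\|_2^2\le q(\phi')\le1+2\Gamma\epsilon\le(1+\Gamma\epsilon)^2$. With \eqref{eq-optM}, this shows that $-\bfM(\phi')\ge\kappa\|\phi'\|_2$ and $-\bfM(\phi')>0$.

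The opposite inequality $-\bfM(\phi')\le\kappa\|\phi'\|_2$ follows from Theorem \ref{thm-approx} and the definition of $\kappa$. Now apply Proposition \ref{prop-filt} to $\phi'$.
\end{proof}

\subsection{The cscK locus in a family}

\begin{prop}\label{prop-family}
Let $(\cX,\cL)\to Z$ be a smooth projective polarized family over a smooth irreducible variety. Suppose that a torus $\bT$ acts on it fiberwise, as a maximal torus of every $\Aut(X_s,L_s)$. If one fiber admits a cscK metric, then so do all fibers over a nonempty Zariski open subset of $Z$.
\end{prop}

\begin{proof}
The weights of $\bT$ on $H^0(X_s,mL_s)$ do not depend on $s$ for $m\gg1$. So the Futaki character vanishes on $\bT$ for every fiber. Extremal metrics persist under small deformations that preserve a maximal compact torus \cite{LS94, ACGT11}. Hence the cscK locus is open in the Euclidean topology.

Suppose that its complement $B$ is Zariski dense. We will show that a very general point of $Z$ lies in $B$, which contradicts Baire's theorem.

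The integers $a$ and $m_0$ can be chosen independently of $s$, and then $b$ is constant. The invariant $\alpha$ has a uniform positive lower bound, because $\alpha(X,H)\ge1/H^n$ for very ample $H$. We use this bound in place of $\alpha$. Below, $C$ and $C_1$ are independent of $s$ and $j$. Fix a large integer $j$, and put $m=j^2$, $r=m+m_0$ and $t=1/j$.

\medskip\noindent
{\bf Step 1: Almost destabilizing metrics of bounded complexity.}
For $s\in B$, let $\phi$ be the metric on $(X_s,L_s)$ given by Theorem \ref{thm-Li}(2). Since $\bfE(\phi)=-1$ and $\bfE^Q(\phi)\le0$, formula \eqref{eq-M} gives $\bfH(\phi)\le g\le b$, in the notation of Proposition \ref{prop-adj}. By \eqref{eq-growth},
\[
|\phi|\le C_1A^{n/(n+1)}\le A/m+N,\qquad N:=\lceil C_1^{n+1}m^n\rceil.
\]
So $u=\max(u_m,-N)$ still satisfies \eqref{eq-um}, and $\delta\le C/j^2$. Proposition \ref{prop-adj} and \eqref{eq-JT} give
\begin{equation}\label{eq-step1}
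\Theta_t(u)\le C/j,\qquad\bfJ_\bT(u)-\big(\bfE(\psi_t(u))-\bfE(u)\big)\ge1-C/j.
\end{equation}
By (P6), we can write
\begin{equation}\label{eq-param}
u=r^{-1}\max_i(\log|e_i|-\lambda_i),\qquad\lambda_i\in\{0,1,\dots,rN\},
\end{equation}
where $(e_i)$ is a basis of $H^0(X_s,rL_s)$ made of $\bT$-eigenvectors.

\medskip\noindent
{\bf Step 2: Semicontinuity.}
The data $(s,(e_i),(\lambda_i))$ in \eqref{eq-param} are parametrized by a scheme $P$ of finite type over $Z$. For $p\in P(\bC)$, let $u^p$ be the corresponding metric and put $\psi^p=\psi_t(u^p)$. Then $-N\le u^p\le\psi^p\le0$. Both metrics are $\bT$-invariant, the second by its characterization in Lemma \ref{lem-adj}.

The metric $u^p$ is defined by the ideal on $X_s\times\bP^1$ generated by the $\tau^{\lambda_i}e_i$ near $\tau=0$, where $\tau$ is the coordinate on $\bC\subset\bP^1$. By equivariant resolution and generic smoothness, $P$ is a finite union of smooth irreducible locally closed subsets $W$ with the following property. Over $W$ the $\lambda_i$ and the weights of the $e_i$ are constant, and these ideals and the fiber over $\tau=0$ have a simultaneous $\bC^*$-equivariant log resolution $\bar\cY_W\to W$.

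On each $W$, the intersection numbers $\bfE(u^p)$ and $\bfE^Q(u^p)$ are constant. So is $\bfJ_\bT(u^p)$, because $\sup(u^p)_\xi=r^{-1}\max_i(\langle\chi_i,\xi\rangle-\lambda_i)$.

The compactified bundles $\bar\cN_p$ of \eqref{eq-N} are the restrictions of one $\bQ$-line bundle on $\bar\cY_W$. Put $c=N+1$. Since $\psi^p+c>0$, the compactified test configuration of $\psi^p+c$ is nef. By the proof of Lemma \ref{lem-adj}, its sufficiently divisible multiples have the same sections as those of $\bar\cN_p+c\,\cY_{p,0}$. Therefore
\[
\vol(\bar\cN_p+c\,\cY_{p,0})=(n+1)V\big(\bfE(\psi^p)+c\big).
\]
By upper semicontinuity of $h^0$, a very general $p'\in W$ minimizes the left side. So for such $p'$,
\begin{equation}\label{eq-step2}
\bfE(\psi^{p'})\le\bfE(\psi^p)\quad\text{for all }p\in W.
\end{equation}

\medskip\noindent
{\bf Step 3: Conclusion.}
Since $B$ is Zariski dense, one of the sets $W$ dominates $Z$ and contains a point $p$ produced in Step 1. Let $p'\in W$ be very general. By \eqref{eq-Theta} and \eqref{eq-step2}, the inequalities \eqref{eq-step1} pass from $u^p$ to $u^{p'}$. Proposition \ref{prop-adj} and \eqref{eq-JT} then give
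\[
\bfM(\psi^{p'})\le C/j,\qquad\bfJ_\bT(\psi^{p'})\ge1-C/j.
\]
A very general point of $Z$ is the image of such a point $p'$. There are only countably many $j$, so a very general fiber carries such a test configuration for every large $j$. By Theorem \ref{thm-Li}(1), it has no cscK metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-open}]
Let $Z\subset S$ be an irreducible closed subset. A maximal torus of the automorphism group of the geometric generic fiber over $Z$ spreads out. It gives a dominant \'etale map $Z'\to Z$, with $Z'$ smooth and irreducible, over which the family carries a fiberwise maximal torus. By Proposition \ref{prop-family}, some nonempty Zariski open subset of $Z$ is either contained in $U$ or disjoint from $U$. By Noetherian induction, $U$ is constructible.

The set where $\Aut(X_s,L_s)/\bC^*$ is finite is Zariski open, and we replace $S$ by it. Let $Z$ be an irreducible component of the Zariski closure of $S(\bC)\setminus U$. If $Z$ met $U$, then Proposition \ref{prop-family}, applied over a resolution of $Z$ with $\bT=\bC^*$ the scalars, would show that $U$ contains a nonempty Zariski open subset of $Z$. This is impossible, since $Z\setminus U$ is Zariski dense in $Z$. So the complement of $U$ is Zariski closed.
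\end{proof}

\end{document}
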